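\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Store}{\textsc{Store}}
\newcommand{\AStore}{\textsc{AtomStore}}
\newcommand{\SetP}{\textsc{Set}}
\newcommand{\run}{\mathrm{run}}
\newcommand{\Facts}{\mathrm{Facts}}
\newcommand{\Used}{\mathrm{Used}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\clo}[1]{\langle #1\rangle}
\newcommand{\sem}[1]{\llbracket #1\rrbracket}
\newcommand{\kw}[1]{\mathsf{#1}}
\newcommand{\Ex}{\mathbb{E}}

\title{The Price of Purity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that purely functional programs can be asymptotically slower than imperative ones, even under lazy evaluation and with no assumption on how they represent data. There is an on-line problem over a finite alphabet which mutable Boolean cells solve in constant time per symbol, and for which every purely functional program needs $\Omega(n\log n/\log\log n)$ steps, while $O(n\log n)$ steps suffice. Pippenger's classical separation assumes strict evaluation and opaque atoms, and Bird, Jones and de Moor showed that laziness defeats it. We remove both assumptions. If opaque atoms are allowed, we obtain the optimal bound $\Omega(n\log n)$ for lazy programs. The main argument only uses the fact that each step of a pure machine is a sound inference from a few earlier facts. A bound of $\Omega(n\log n/(\log\log n)^2)$ therefore survives the addition of immutable arrays, word arithmetic and memoisation. In this richer setting, updatable arrays and union--find on $m$ elements need amortised time $\Omega(\log m/\log\log m)$.
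\end{abstract}

\section{Introduction}

Any statement about running time presupposes a unit of cost. For functional programs the customary unit is one transition of an abstract machine for the $\lambda$-calculus. This unit is independent of hardware and lends itself to equational reasoning. Dal Lago and Petit~\cite{DLP} show how far such reasoning goes. Their inference algorithm for linear dependent types turns a \textsf{PCF} term into first-order equations and proof obligations which bound its number of machine steps, and the method is complete relative to an oracle for the obligations.

A precise analysis of \emph{programs} leaves open a question about \emph{problems}. Measured in this unit, is the best functional program as fast as the best imperative one? Invariance theorems~\cite{ADL,FKR} answer yes up to a polynomial, but this is too coarse for an analysis which tells $n$ from $n\log n$. The finer question is an old one~\cite{PMN}. Keeping the store in a tree removes assignment at the price of a logarithmic factor, and the issue is whether this price must ever be paid.

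Pippenger~\cite{Pip} proved that it must, for on-line computation and under two assumptions. The pure language is \emph{strict}, and the input contains \emph{atoms}, which programs can move around but cannot inspect or encode. Bird, Jones and de Moor~\cite{BJM} then solved his problem in linear time with a lazy pure program. Two questions have remained open since, as far as we know. Can laziness always replace assignment at constant cost? And is there any separation, even for strict programs, when the data are ordinary bits?

In this paper we answer both: laziness cannot replace assignment, and atoms are not needed. The separating problem, \Store, asks to execute on-line a stream of instructions which build a pointer structure and read and write bits in its nodes. With mutable cells, $n$ instructions take time $O(n)$. Without them, time $O(n\log n)$ is enough, and we prove the following lower bounds.\footnote{Earlier results, and the origin of the techniques we use, are discussed in Section~\ref{sec:rw}.}
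\begin{center}
\begin{tabular}{llll}
Pure programs & Data & Lower bound & \\ \hline
strict or lazy & finite alphabet & $\Omega(n\log n/\log\log n)$ & Theorem~\ref{thm:local}\\
strict or lazy & atoms & $\Omega(n\log n)$ & Theorem~\ref{thm:atoms}\\
also with arrays, words, memo tables & finite alphabet & $\Omega(n\log n/(\log\log n)^2)$ & Theorem~\ref{thm:general}
\end{tabular}
\end{center}
The same method bounds the cost of purely functional updatable arrays and union--find (Theorem~\ref{thm:set}). Thus the primitives for in-place update offered by linear types~\cite{Wad} and by state monads~\cite{LPJ} add asymptotic power to a lazy language.

Where does the slowdown come from? Its source is the property which makes equational cost analysis possible. Everything a pure machine writes in its heap is an equation that stays true forever. Such an equation can record that something has happened, but it cannot testify that nothing has happened since.

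\section{Purity at a Glance}

Consider a program which owns $m$ Boolean cells, called \emph{items}, and many fixed lists, each pointing to $k=\log m$ items. Two kinds of request arrive: change an item, or report the items of a given list. Naming an item or a list takes $O(k)$ input symbols, and an imperative program serves either request in $O(k)$ steps.

A pure program cannot afford to rebuild all the lists which mention an item when that item changes. It can store names in the lists and look each name up in a tree, spending $k^2$ steps per report. We want to show that nothing is much better.

There are two obstacles. First, bits can be hashed, packed and mixed, so we may not assume that an item is stored at any particular place. Second, a lazy machine does modify its heap. A suspended computation is overwritten by its value, and everything that shares it sees the change. Since the suspension may depend on input which arrives after its creation, old data can come to point at new data.

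\subsection{Laziness and the Cost of Saying No}

When an imperative program finds $0$ in a cell, it learns that the cell was once $0$, and also that it has not been changed to $1$ in the meantime. The second piece of information concerns all the input received since the cell was written.

A lazy program learns nothing of this kind. It cannot test whether a suspension has been evaluated, and the value it gets does not depend on when evaluation takes place. Whatever it reads is a consequence of the input which was available when that thing was written. So when it reports that an item is $0$, the few cells it has read must exclude, for every stretch of the recent past, that the item was set during that stretch.

We cut the past into about $k/\log k$ stretches of geometrically growing length. We show that a typical report needs about $k/\log k$ cells from each of them, whatever encoding is used. A machine which can only follow pointers loses a further factor $\log k$, for a total of $k^2/\log k$ steps per report.

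\section{Programs and Machines, Formally}

Logarithms are in base $2$, and $[m]=\{0,\dots,m-1\}$. Constants hidden in lower bounds may depend on the program or machine.

\subsection{On-line Problems}

An \emph{on-line problem} over a finite alphabet $\Sigma$ is a function $f:\Sigma^+\to\{0,1\}$. It is solved in rounds. On an input $\sigma=\sigma_1\sigma_2\cdots$, round $j$ receives $\sigma_j$ and prints $f(\sigma_1\cdots\sigma_j)$. The \emph{time} $T(n)$ of a machine is the largest total number of steps in its first $n$ rounds. Lower bounds on $T(n)$ thus allow for amortisation.

\begin{definition}[The Problem \Store]
A store consists of nodes, each holding a bit and two pointers to nodes, and of five registers pointing to nodes. Initially there is one node, with bit $0$, and all pointers lead to it. The alphabet consists of the instructions
\[
X:=\kw{new}(Y,Z),\quad X:=Y,\quad X:=Y.\kw{left},\quad X:=Y.\kw{right},\quad
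\kw{write}_0\,X,\quad \kw{write}_1\,X,\quad \kw{read}\,X,
\]
where $X,Y,Z$ range over the registers. The first creates a node with bit $0$ and pointers $Y,Z$. The last three act on the bit of the node $X$. The output of $\kw{read}\,X$ is that bit, and all other instructions output $0$.
\end{definition}

\begin{proposition}[Upper Bounds]\label{prop:upper}
\Store\ can be solved in constant time per round with Boolean references, and in time $O(n\log n)$ by a strict pure program.
\end{proposition}
\begin{proof}
In the first case, represent a node by its two successors and a reference. In the second, replace the reference by the serial number of the node, written as a list of binary digits, and keep the bits in a binary trie indexed by serial numbers. Incrementing the counter, searching the trie and copying one of its paths each take $O(\log n)$ steps.
\end{proof}

\subsection{Terms}

Our language is untyped \textsf{PCF} with constructors, recursive bindings and strict bindings:
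\begin{align*}
t &::= x \mid \lambda x.t \mid c(x_1,\dots,x_r) \mid \underline{n} \mid
   \kw{letrec}\ x_1=t_1,\dots,x_r=t_r\ \kw{in}\ t \mid E[t],\\
E &::= \Box\,x \mid \kw{case}\ \Box\ \kw{of}\ \{c(\vec x)\to t_c\}_c \mid
   \kw{let!}\ x=\Box\ \kw{in}\ t \mid \kw{s}(\Box) \mid \kw{p}(\Box) \mid
   \kw{ifz}\ \Box\ \kw{then}\ t\ \kw{else}\ t'.
\end{align*}
Call-by-need application is $\kw{letrec}\ x=t'\ \kw{in}\ t\,x$ with $x$ fresh. Call-by-value application uses $\kw{let!}$ instead, and call-by-name is obtained by hiding arguments under a dummy abstraction. Cyclic data can be built with $\kw{letrec}$. A \emph{program} is a closed term $P$. It is applied to the lazy list of input symbols, which are nullary constructors, and returns the lazy list of outputs.

\subsection{The Abstract Machine}

We use the standard lazy machine~\cite{Lau,Ses}, with its stack allocated in the heap and with a driver for input and output. A \emph{closure} $C=\clo{t;\xi}$ is a term with a map $\xi$ from its free variables to addresses. Environments are always tacitly restricted to free variables. A \emph{value} $V$ is a closure of an abstraction, a constructor or a numeral. We write $\clo{\alpha}$ for a closure $\clo{x;x\mapsto\alpha}$, and $c(\vec\alpha)$ for a constructor value. A state is either $C\star\kappa$, where $\kappa$ is the address of the top stack frame, or $\kw{idle}_j(\iota,\omega)$. The latter begins round $j$. In it, $\omega$ is the address of the remaining output, and $\iota$ is the address, still empty, of the remaining input.

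\begin{figure}[t]
\[
\begin{array}{l|l|l|l|l}
 & \text{State} & \text{Cell read} & \text{Cells written} & \text{Next state}\\ \hline
(\mathit{init}) & & & \omega\mapsto\clo{P\,x;x\mapsto\iota} & \kw{idle}_1(\iota,\omega)\\
(\mathit{in}) & \kw{idle}_j(\iota,\omega) & &
   \iota\mapsto\kw{cons}(\alpha,\iota'),\ \alpha\mapsto\sigma_j, & \clo{\omega}\star\kappa\\
 & & & \kappa\mapsto\kw{list}_j(\iota') & \\
(\mathit{head}) & \kw{cons}(\alpha,\omega)\star\kappa & \kappa\mapsto\kw{list}_j(\iota) &
   \kappa'\mapsto\kw{bit}_j(\iota,\omega) & \clo{\alpha}\star\kappa'\\
(\mathit{out}) & \underline{n}\star\kappa & \kappa\mapsto\kw{bit}_j(\iota,\omega) & &
   \kw{idle}_{j+1}(\iota,\omega)\\ \hline
(\mathit{val}) & \clo{\alpha}\star\kappa & \alpha\mapsto V & & V\star\kappa\\
(\mathit{force}) & \clo{\alpha}\star\kappa & \alpha\mapsto C &
   \kappa'\mapsto\kw{upd}(\alpha,\kappa) & C\star\kappa'\\
(\mathit{upd}) & V\star\kappa & \kappa\mapsto\kw{upd}(\alpha,\kappa') & \alpha\mapsto V & V\star\kappa'\\
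(\mathit{let}) & \clo{\kw{letrec}\ \vec x=\vec t\ \kw{in}\ t;\xi}\star\kappa & &
   \alpha_i\mapsto\clo{t_i;\xi'}\ \text{for all } i & \clo{t;\xi'}\star\kappa\\
(\mathit{push}) & \clo{E[t];\xi}\star\kappa & & \kappa'\mapsto\clo{E;\xi}\cdot\kappa & \clo{t;\xi}\star\kappa'\\
(\mathit{pop}) & V\star\kappa & \kappa\mapsto\clo{E;\xi}\cdot\kappa' & \text{see text} & C\star\kappa'
\end{array}
\]
\caption{The lazy machine. Addresses which occur only in the last two columns are fresh.}
\label{fig:machine}
\end{figure}

The rules are in Figure~\ref{fig:machine}. Rule (\textit{init}) counts as part of round $1$, and (\textit{out}) prints $n$ and ends a round. Rule (\textit{force}) applies when $C$ is not a value, and it empties $\alpha$ until the matching update. In (\textit{let}), $\xi'=\xi[\vec x\mapsto\vec\alpha]$. In (\textit{pop}), $C$ results from the usual contraction of $E$ against $V$: a $\beta$-step, the choice of a branch, or an arithmetic operation. If $E$ is $\kw{let!}\ x=\Box\ \kw{in}\ t$, then a fresh cell $\alpha\mapsto V$ is written and $C=\clo{t;\xi[x\mapsto\alpha]}$.

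The machine is stuck if it needs an empty cell. Hence suspensions may refer to future input, but may not demand it before it arrives. The program \emph{solves} $f$ if, on every input, every round terminates and prints the right bit.

\subsection{Deductive Machines}

The lower bounds use very little of this machine, and we now isolate what they need. A \emph{fact} is an expression $F(\alpha_1,\dots,\alpha_r)$, where the \emph{label} $F$ is a finite string and the \emph{names} $\alpha_i$ are natural numbers. An \emph{interpretation} consists of a nonempty set $D$ and, for each label $F$ of arity $r$, a subset of $\Sigma^\omega\times D^r$. A \emph{valuation} $\rho$ maps names to $D$. The pair $(\sigma,\rho)$ \emph{satisfies} the fact above if $(\sigma,\rho(\alpha_1),\dots,\rho(\alpha_r))$ lies in this subset.

\begin{definition}[Deductive Machines]\label{def:ded}
A \emph{deductive machine} for $f$, with constant $b$, consists of an interpretation and, for each $u\in\Sigma^*$, a finite sequence of steps $\run(u)$. This sequence is divided into $|u|$ nonempty rounds, which are also the first rounds of every $\run(uv)$. A step has at most $b$ facts as \emph{conclusions}, and at most $b$ conclusions of earlier steps as \emph{premises}. A name is \emph{fresh} at the first step in which it occurs. The last step of a round prints a bit. We require the following.
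\begin{enumerate}
\item Every fact in the first $T$ steps has at most $b$ names and is encoded in at most $b\log(|\Sigma|+T)$ bits.
\item Consider a step in round $j$ of $\run(u)$, and any $(\sigma,\rho)$ which satisfies its premises and has $\sigma_j=u_j$. Then $\rho$ can be changed on the names fresh at this step so that the conclusions are satisfied.
\item If, in the same situation, the step prints $y$, then $f(\sigma_1\cdots\sigma_j)=y$.
\end{enumerate}
\end{definition}

In Conditions 2 and 3, $\sigma$ need not agree with $u$ before position $j$. The past can be invoked only through the premises. The \emph{choice} of the next step, on the other hand, is free of charge and may depend on the whole past.

Let $\Facts(u)$ be the set of all conclusions in $\run(u)$. Induction on the run, using Condition 2 alone, gives \emph{consistency}: if $\sigma$ extends $u$, then $(\sigma,\rho)$ satisfies $\Facts(u)$ for some $\rho$. Indeed, each step changes the valuation only on names which no earlier fact mentions.

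\begin{definition}[Locality]\label{def:local}
A machine is \emph{local} if its facts are divided into \emph{states} and \emph{cells}, the first name of a cell being its \emph{owner}, in such a way that in every run:
\begin{enumerate}
\item each name owns at most $b$ cells;
\item each step concludes exactly one state, and the premises of the next step are that state and some cells whose owners occur in it;
\item each name in a conclusion is fresh or occurs in a premise.
\end{enumerate}
We draw an edge from a fact to a cell when the owner of the cell occurs in the fact. This makes $\Facts(u)$ a directed graph of out-degree at most $\Delta=b^2$.
\end{definition}

\subsection{Key Properties}\label{sec:key}

\begin{proposition}[Evaluation Is Deduction]\label{prop:lazy}
If a program $P$ solves $f$, then the lazy machine running $P$ is a local deductive machine for $f$.
\end{proposition}
\begin{proof}
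Names are addresses, allocated consecutively. The premises of a step are in the first two columns of Figure~\ref{fig:machine}, and its conclusions are in the last two. A label consists of one of finitely many pieces of code, possibly with a numeral or a round number. After $T$ steps all these numbers and all addresses are $O(T)$, which gives Condition 1. An address receives one initial content and at most one update. Indeed, once forced it is empty until its update frame is popped, and afterwards it holds a value. The rest of locality is visible in the figure.

Let $D$ be the usual domain of lazy values, $D\cong([D\to D]+\mathbb{N}+\sum_c D^{\mathrm{arity}(c)})_\bot$. Let $\sem{C}\rho$ be the standard denotation of a closure, where $\kw{letrec}$ is a least fixed point and each $E$ is a strict function of its hole~\cite{Lau}. Values denote elements other than $\bot$, and contractions preserve denotations. Given $\sigma$, let $\In_j\in D$ be the list $\sigma_j,\sigma_{j+1},\dots$, and let $\Out_j=\mathrm{tail}^{j-1}(\sem{P}\,\In_1)$. We interpret facts as equations:
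\[
\begin{array}{l@{\qquad}l}
\alpha\mapsto C & \rho(\alpha)=\sem{C}\rho\\
C\star\kappa & \rho(\kappa)=\sem{C}\rho\\
\kappa\mapsto\clo{E;\xi}\cdot\kappa' & \rho(\kappa')=(\sem{\clo{E;\xi}}\rho)(\rho(\kappa))\\
\kappa\mapsto\kw{upd}(\alpha,\kappa') & \rho(\kappa)=\rho(\alpha)=\rho(\kappa')\\
\kw{idle}_j(\iota,\omega) & \rho(\iota)=\In_j,\quad \rho(\omega)=\Out_j\\
\kappa\mapsto\kw{list}_j(\iota) & \rho(\kappa)=\Out_j,\quad \rho(\iota)=\In_{j+1}\\
\kappa\mapsto\kw{bit}_j(\iota,\omega) & \rho(\kappa)=\mathrm{head}(\Out_j),\quad
   \rho(\iota)=\In_{j+1},\quad \rho(\omega)=\Out_{j+1}.
\end{array}
\]
Thus the name of a frame stands for the value which that frame is waiting for.

For Condition 2 we have to give values to the fresh names. In (\textit{init}), (\textit{in}) and (\textit{head}) they are the pieces of input and output prescribed by the table, with $\rho(\alpha)=\sigma_j$ in (\textit{in}). In (\textit{force}), take $\rho(\kappa')=\rho(\alpha)$. In (\textit{push}), take $\rho(\kappa')=\sem{\clo{t;\xi}}\rho$. In (\textit{let}), take the least solution of the bindings. For $\kw{let!}$, take $\rho(\alpha)=\sem{V}\rho$. The conclusions of each rule then follow from its premises by transitivity of equality and the clauses of the semantics. In particular, the premises of (\textit{upd}) give $\sem{V}\rho=\rho(\kappa)=\rho(\alpha)=\rho(\kappa')$, so overwriting $\alpha$ requires no change to $\rho$.

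Consistency is now available. Applied to the run on $\sigma_1\cdots\sigma_j$, which prints correctly, it shows that $\mathrm{head}(\Out_j)=f(\sigma_1\cdots\sigma_j)$ for every $\sigma$. The premises of (\textit{out}) say that $\mathrm{head}(\Out_j)=n$. This proves Condition 3.
\end{proof}

\paragraph{Machines Without Updates.}
Consider a deterministic pointer machine solving $f$ which fills each cell on allocation and never changes it. It is local and deductive for a simpler reason. Include the round number and the allocation counter in the state. Copy the addresses of each fact into its label, and let $(\sigma,\rho)$ satisfy a fact when that state or cell appears in the run on $\sigma$. If $\sigma$ satisfies the premises of a step and supplies the same input symbol, then the run on $\sigma$ performs that very step. This covers the \textsf{CEK} and Krivine machines of~\cite{DLP}, equipped with commands for input and output, as well as pure Lisp with pointer equality.

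\paragraph{Richer Languages.}
The proof of Proposition~\ref{prop:lazy} accommodates further primitives, though possibly at the loss of locality. Operations on words of logarithmic length are just more contractions. An immutable array $\alpha$ contributes one fact $\rho(\alpha)[i]=\rho(\gamma_i)$ for each entry as it is filled, and constant-time indexing takes this fact as a premise. An entry in a memo table is a fact $\rho(\alpha)\,\rho(\gamma)=\rho(\gamma')$. A hit takes the entry as a premise. A miss merely causes an evaluation, which is sound whether or not the entry exists.

\medskip
We now turn to the two properties on which the lower bounds rest. Call the steps of $\run(uv)$ after $\run(u)$ the \emph{continuation}. Let $\Used(u,v)$ be the set of premises of these steps which have not been concluded earlier in the continuation. Then $\Used(u,v)\subseteq\Facts(u)$, and the continuation has at least $|\Used(u,v)|/b$ steps.

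\begin{lemma}[Replay]\label{lem:replay}
In a deductive machine, if $|u'|=|u|$ and $\Used(u,v)\subseteq\Facts(u')$, then $f(u'v')=f(uv')$ for every nonempty prefix $v'$ of $v$.
\end{lemma}
\begin{proof}
Let $\sigma$ extend $u'v$. By consistency, some $(\sigma,\rho)$ satisfies $\Facts(u')$, and hence $\Used(u,v)$. Follow the continuation of $\run(u)$ on $v$, maintaining a valuation which satisfies $\Used(u,v)$ and all conclusions of the continuation so far. The premises of the next step are among these facts, and $\sigma$ has the right symbol in its round, so Condition 2 applies. The names fresh at this step occur in none of the facts maintained, so the invariant is preserved. By Condition 3, the bits printed, which are correct for $uv$, are correct for $\sigma$ as well.
\end{proof}

Notice that the machine need not \emph{behave} after $u'$ as it does after $u$. Other suspensions may have been evaluated, for instance. Only the answers are claimed to agree.

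\begin{lemma}[Connectedness]\label{lem:conn}
In a local machine, let $u,v$ be nonempty. Then $\Used(u,v)$ has a spanning tree whose root is the last state of $\run(u)$ and whose edges point away from the root. Every name which occurs both in $\run(u)$ and in the continuation occurs in $\Used(u,v)$.
\end{lemma}
\begin{proof}
Call a name old if it occurs in $\run(u)$. We grow the tree along the continuation, starting from the root, and maintain that every old name met so far occurs in the tree. Any further member of $\Used(u,v)$ is a cell whose owner is old and occurs in the current state. That owner already occurs in a fact of the tree, to which we attach the cell. Conclusions bring no other old names, by Condition 3 of locality.
\end{proof}

\section{Certifying Absence}

This section is purely combinatorial. It bounds the size of certificates drawn from a collection which can only grow.

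\subsection{An Informal Account}

Suppose that $r$ random items were marked during some stretch of time, and that much less has happened since. Suppose also that most lists can be reported using few facts from that stretch. Then a small part of these facts, together with all older and all younger facts, suffices for many lists. If many lists always cover half of the items, we obtain a proof that the $r$ marks avoid some fixed quarter of the items. This event has probability $(3/4)^r$. But the older facts are independent of the marks, and the rest of the proof is much shorter than $r$ bits. There are too few such proofs to account for most choices of the marks.

\subsection{Preliminaries}

Let $m=2^k$ with $k\geq3$. A family $(S_a)_{a\in A}$ of subsets of $[m]$ is \emph{$\delta$-covering} if $|\bigcup_{a\in A'}S_a|\geq m/2$ for every $A'\subseteq A$ with $|A'|\geq\delta|A|$.

\begin{lemma}\label{lem:family}
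There is a $(6/m)$-covering family of $m^2$ subsets of $[m]$, each of size $k$, in which any two distinct items lie together in at most $6k^2$ members.
\end{lemma}
\begin{proof}
Choose the sets independently and uniformly. If $\mu$ is a positive integer, a binomial variable of mean at most $\mu$ reaches $6\mu$ with probability at most $(\mathrm{e}/6)^{6\mu}\leq2^{-6\mu}$. A fixed set of fewer than $m/2$ items contains $S_a$ with probability at most $2^{-k}$. So it contains at least $6m$ members with probability at most $2^{-6m}$. A fixed pair lies in $S_a$ with probability at most $k^2/m^2$. So it lies in at least $6k^2$ members with probability at most $2^{-6k^2}$. Finally, $2^m2^{-6m}+m^22^{-6k^2}<1$.
\end{proof}

Fix a family $(S_a)_{a\in A}$. An \emph{operation} is a pair $(a,i)\in A\times[m]$, to be read as ``report $S_a$, then mark $i$''. A \emph{history} $h$ is a sequence of operations, and $h_\tau$ is its prefix of length $\tau$. Marks expire: $B(h)$ is the set of items marked by the last $\min(|h|,m/4)$ operations of $h$. In particular $|B(h)|\leq m/4$.

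\begin{definition}[Certificate Schemes]\label{def:scheme}
Let $R,g,w$ be positive integers, with $R$ even and $R\geq m/4$. A \emph{certificate scheme} gives to each history $h$ of length at most $R$ a set $\Psi(h)$ of binary strings of length less than $w$, called \emph{witnesses}. For $|h|<R$ and $a\in A$ it also gives a set $K(h,a)\subseteq\Psi(h)$. We require that:
\begin{enumerate}
\item $\Psi(h_\tau)\subseteq\Psi(h)$ for all $\tau\leq|h|$, and $|\Psi(h)|\leq gR$;
\item if $|h'|=|h|$ and $K(h,a)\subseteq\Psi(h')$, then $B(h')\cap S_a=B(h)\cap S_a$.
\end{enumerate}
The \emph{cost} of the scheme is $\Ex\,|K(h_\tau,a)|$, where the history $h$ of length $R$, the time $\tau\in\{R/2,\dots,R-1\}$ and the index $a\in A$ are uniform and independent.
\end{definition}

\subsection{The Size of Certificates}

\begin{theorem}[Certificate Bound]\label{thm:cert}
Let the family be $\delta$-covering, and let $q\geq0$ and $\beta$ be integers with
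\[
\beta\geq128(q+1)gw \qquad\text{and}\qquad 2\delta\beta^q\leq1.
\]
Then every certificate scheme with parameters $R,g,w$ has cost at least $\frac{q+1}{4}\lfloor\log_\beta(m/8)\rfloor$.
\end{theorem}
\begin{proof}
For $1\leq e\leq\log_\beta(m/8)$, let \emph{epoch $e$} consist of the operations numbered $\tau-\beta^e+1,\dots,\tau-\beta^{e-1}$. They exist, and their marks belong to $B(h_\tau)$, because $\beta^e\leq m/8\leq\tau$. Their number is $r=\beta^e-\beta^{e-1}\geq\beta^e/2\geq64$. Split $\Psi(h_\tau)$ into the witnesses which appeared before, during and after the epoch:
\[
O_e=\Psi(h_{\tau-\beta^e}),\qquad
W_e=\Psi(h_{\tau-\beta^{e-1}})\setminus O_e,\qquad
Y_e=\Psi(h_\tau)\setminus\Psi(h_{\tau-\beta^{e-1}}).
\]
The sets $W_e$ are pairwise disjoint. It therefore suffices to prove, for each $e$, that
\begin{equation}\label{eq:epoch}
\Ex\,|K(h_\tau,a)\cap W_e|\geq(q+1)/4.
\end{equation}

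\emph{Typical sizes.} For a fixed $h$, each of its at most $gR$ witnesses lies in $W_e$ for at most $\beta^e$ of the $R/2$ values of $\tau$, and in $Y_e$ for at most $\beta^{e-1}$ of them. Hence $\Ex|W_e|\leq2g\beta^e$ and $\Ex|Y_e|\leq2g\beta^{e-1}$. By Markov's inequality, with probability at least $3/4$,
\begin{equation}\label{eq:sizes}
|W_e|\leq16g\beta^e\qquad\text{and}\qquad|Y_e|\leq16g\beta^{e-1}.
\end{equation}
Call $h_\tau$ \emph{cheap} if \eqref{eq:sizes} holds and $|K(h_\tau,a)\cap W_e|\leq q$ for at least half of the indices $a$. We claim that $h_\tau$ is cheap with probability at most $1/4$. Granting this, with probability at least $1/2$ more than half of the indices have $|K(h_\tau,a)\cap W_e|\geq q+1$, and \eqref{eq:epoch} follows.

\emph{Cheap histories have short summaries.} Let $h_\tau$ be cheap. Partition $W_e$ into $\beta$ blocks, possibly empty, of size at most $16g\beta^{e-1}$. For at least half of the indices, $K(h_\tau,a)\cap W_e$ lies in the union of some $q$-tuple of blocks. There are $\beta^q$ tuples, so one such union $Z$ serves at least $|A|/(2\beta^q)\geq\delta|A|$ indices. Choose one, and call $M=Z\cup Y_e$ the \emph{summary} of $h_\tau$. Then
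\begin{equation}\label{eq:served}
K(h_\tau,a)\subseteq O_e\cup M\subseteq\Psi(h_\tau)
\qquad\text{for at least $\delta|A|$ indices $a$.}
\end{equation}
A summary has at most $Q=16(q+1)g\beta^{e-1}$ elements, taken from $2^w-1$ possible strings. So the number of possible summaries is at most $2^{wQ}\leq2^{\beta^e/8}\leq2^{r/4}$.

\emph{Each summary is unlikely.} Fix $\tau$, and fix all of $h_\tau$ except the $r$ items marked in epoch $e$. These items remain uniform and independent, and $O_e$ is now fixed. Let $M$ be the summary of some cheap history $h^*$ compatible with these choices. Let $U$ be the union of the sets $S_a$ over the indices which \eqref{eq:served} gives for $h^*$. The family is $\delta$-covering, so $|U|\geq m/2$ and $|U\setminus B(h^*)|\geq m/4$.

If a compatible history $h'$ is also cheap with summary $M$, then $K(h^*,a)\subseteq O_e\cup M\subseteq\Psi(h')$ for all these indices. By Definition~\ref{def:scheme}, $B(h')\cap U=B(h^*)\cap U$. Thus all $r$ items which $h'$ marks in epoch $e$ avoid $U\setminus B(h^*)$. This has probability at most $(3/4)^r$. Summing over summaries, the probability of being cheap is at most $2^{r/4}(3/4)^r\leq0.9^{\,r}\leq1/4$, as claimed.
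\end{proof}

\begin{corollary}\label{cor:cert}
Suppose that $g$ and $w$ are bounded by a fixed polynomial in $k$. Then every certificate scheme has cost $\Omega(k^2/\log^2k)$ for the family of Lemma~\ref{lem:family}, and cost $\Omega(k/\log k)$ for the family of all singletons.
\end{corollary}
\begin{proof}
Take $\beta=128(k+1)gw$, so that $\log\beta=O(\log k)$. In the first case $\delta=6/m$, and we take $q=\lfloor\log_\beta(m/12)\rfloor\leq k$. In the second, $\delta=1/2$ and $q=0$.
\end{proof}

\section{The Lower Bound at Work}

\subsection{The Hard Inputs}\label{sec:inputs}

Let $n$ be large, $k=\lfloor(\log n)/3\rfloor$ and $m=2^k$, and take the family of Lemma~\ref{lem:family}. Our inputs for \Store\ begin with a fixed \emph{prologue}. It builds a complete binary tree of depth $k$, whose $m$ leaves are the items. It then builds a complete binary tree of depth $2k$, whose leaf number $a$ is the first node of a list of pointers to the items in $S_a$.

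Two registers hold the roots. A third holds a linked stack of finished subtrees, and the other two, $X$ and $Y$, are temporaries. Pushing, popping and pairing take $O(1)$ instructions, and fetching an item takes $k+1$. The prologue thus has length $O(m^2k^2)$, which is at most $n/2$.

The word $v_a$ reports $S_a$. It loads the second root into $X$, descends $2k$ levels, and then repeats $k$ times the instructions
\[
Y:=X.\kw{left};\qquad \kw{read}\,Y;\qquad X:=X.\kw{right}.
\]
An operation $(a,i)$ following a history $h$ is encoded by $v_a$ and two writes, each preceded by the instructions which fetch its item. The first writes $1$ in $i$. The second concerns the item whose mark has just expired, or $i$ again if none has. It writes $1$ if this item belongs to $B(h\,(a,i))$, and $0$ otherwise. Every operation takes exactly $7k+5$ instructions.

Let $u(h)$ be the prologue followed by the encoding of $h$. Its length depends only on $|h|$, and after it the items with bit $1$ are precisely those of $B(h)$. Let $R$ be the largest even number such that $|u(h)|\leq n$ when $|h|=R$. Then $R=\Theta(n/k)$ and $m=o(R)$.

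In a random history, the index reported by operation $\tau+1$ is uniform and independent of $h_\tau$. Adding up the steps spent on reports, we get for any deductive machine, under the distribution of Definition~\ref{def:scheme},
\begin{equation}\label{eq:time}
T(n)\ \geq\ \frac{R}{2b}\cdot\Ex\,|\Used(u(h_\tau),v_a)|.
\end{equation}
In the proofs of Theorems~\ref{thm:general}, \ref{thm:local} and~\ref{thm:atoms} we may assume that $T(n)\leq nk^2$, since otherwise there is nothing to prove for this $n$. A run on at most $n$ symbols then has $O(k^3R)$ facts, of $O(k)$ bits each.

\subsection{Finite Alphabets}

\begin{theorem}\label{thm:general}
Every deductive machine for \Store\ has $T(n)=\Omega(n\log n/(\log\log n)^2)$.
\end{theorem}
\begin{proof}
Put $\Psi(h)=\Facts(u(h))$ and $K(h,a)=\Used(u(h),v_a)$. The outputs on $v_a$ spell out $B(h)\cap S_a$. By Lemma~\ref{lem:replay} this is therefore a certificate scheme, with $g=O(k^3)$ and $w=O(k)$. Corollary~\ref{cor:cert} and \eqref{eq:time} give $T(n)=\Omega(Rk^2/\log^2k)=\Omega(nk/\log^2k)$.
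\end{proof}

A local machine reads connected sets of facts, and there are few small connected sets. So we can afford to regard each of them as a single witness.

\begin{theorem}[The Price of Purity]\label{thm:local}
Every local deductive machine for \Store\ has
\[
T(n)=\Omega(n\log n/\log\log n).
\]
In particular, this holds for every program which solves \Store\ on the lazy machine.
\end{theorem}
\begin{proof}
Let $\ell=\lceil\log k\rceil$. A \emph{cluster} is a set of at most $\ell$ facts, all reachable from one of them by paths inside the set. It can be described by its root and a depth-first traversal. The traversal has fewer than $2\ell$ moves, each of which follows one of $\Delta$ edges or goes back. So $\Facts(u)$ contains at most $(\Delta+1)^{2\ell}|\Facts(u)|=k^{O(1)}|\Facts(u)|$ clusters.

Let $\Psi(h)$ be the set of clusters contained in $\Facts(u(h))$, each encoded by listing its facts in a fixed order. These sets grow with $h$, and we can take $g=k^{O(1)}$ and $w=O(k\ell)$.

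Let $N=|\Used(u(h),v_a)|$. A tour around the spanning tree of Lemma~\ref{lem:conn} is a sequence of $2N-1$ facts in which consecutive facts are adjacent in the tree. Cut it into at most $2N/\ell+1$ segments of length at most $\ell$. The facts of a segment form a connected part of a rooted tree, hence a cluster. Let $K(h,a)$ be the set of these clusters. If $K(h,a)\subseteq\Psi(h')$, then $\Used(u(h),v_a)\subseteq\Facts(u(h'))$, so Lemma~\ref{lem:replay} again shows that we have a certificate scheme.

By Corollary~\ref{cor:cert}, the expectation of $2N/\ell+1$ is $\Omega(k^2/\log^2k)$. The expectation of $N$ is therefore $\Omega(k^2/\log k)$, and \eqref{eq:time} gives $T(n)=\Omega(nk/\log k)$. The last assertion follows from Proposition~\ref{prop:lazy}.
\end{proof}

\subsection{Atoms}

In Pippenger's symbolic setting we can remove the last factor $\log\log n$. Let \AStore\ be the variant of \Store\ in which each instruction $\kw{write}\,X$ comes with a new atom, to be stored in the node $X$. The instruction $\kw{read}\,X$ prints the atom stored there, or $0$ if there is none. Proposition~\ref{prop:upper} holds as before, with references to atoms.

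In the machine, rule (\textit{in}) allocates a cell $\gamma\mapsto\kw{atom}(\gamma)$ and passes $\gamma$ as an argument of the instruction. Programs can neither build nor match the constructor $\kw{atom}$, and rule (\textit{out}) may print its values. We identify the atom with the name $\gamma$. The machine is still local, and an atom can be printed only from a state in which it occurs. Nothing else is used below.

\begin{theorem}[Optimal Separation]\label{thm:atoms}
Every program which solves \AStore\ on the lazy machine has $T(n)=\Omega(n\log n)$.
\end{theorem}
\begin{proof}
Keep the prologue and the parameters of Section~\ref{sec:inputs}. For $\tau=1,\dots,R$, operation $\tau$ now reports an independent uniformly chosen set $S_a$, and then writes a new atom in item $\tau\bmod m$. Let $u^\tau$ be the input up to the end of operation $\tau$.

Let $d=\lfloor k/(4\log(\Delta+1))\rfloor$. Paths of length at most $d$ from a given fact reach at most $(\Delta+1)^d\leq m^{1/4}$ facts. Call two distinct atoms \emph{close at time $\tau$} if both occur among the facts reached in this way, within $\Facts(u^\tau)$, from a single fact. Close atoms stay close. So at most $bT(n)\cdot(bm^{1/4})^2$ pairs are ever close in a run.

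Let $N_\tau$ count the pairs which are close at time $\tau$ and whose atoms are both stored in items at that time. An atom is stored for at most $m$ values of $\tau$, so in every run
\[
\textstyle\sum_\tau N_\tau\leq b^3\,T(n)\,m^{3/2}.
\]
Given $u^\tau$, the next report contains a close pair with probability at most $6k^2N_\tau/m^2$, by Lemma~\ref{lem:family}. The expected number of such reports is thus at most $6k^2b^3T(n)/\sqrt m=o(R)$. From time $m$ on, every item holds an atom. Hence in some run at least $R/2$ reports print $k$ distinct atoms, no two of which are close when the report begins.

Consider such a report, and the spanning tree of $\Used(u^\tau,v_a)$ given by Lemma~\ref{lem:conn}. Each of the $k$ atoms occurs in some fact of the tree. Take this fact together with its $d$ nearest ancestors, or all its ancestors if there are fewer. The $k$ sets so obtained are disjoint, since a common fact would make two atoms close. At most one of them contains the root, and the others have $d+1$ elements. The report therefore takes at least $(k-1)(d+1)/b=\Omega(k^2)$ steps, and $T(n)=\Omega(Rk^2)=\Omega(nk)$.
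\end{proof}

\subsection{Arrays and Union--Find}

Suppose, finally, that a whole machine word can be received in one step. For $m=2^k$, let $\SetP_m$ be the problem of maintaining an initially empty subset of $[m]$ under the instructions $\kw{insert}\,i$ and $\kw{member}\,i$.

\begin{theorem}\label{thm:set}
Every deductive machine for $\SetP_m$ has $T(m/2)=\Omega(m\log m/\log\log m)$, where the hidden constant depends only on $b$. Conversely, for an absolute constant $b$, there are deductive machines for $\SetP_m$ with $T(n)=O(n\log m/\log\log m)$.
\end{theorem}
\begin{proof}
For the lower bound, assume $T(m/2)\leq mk$. Take the family of singletons and $R=m/4$, so that no mark expires. Let $v_a$ be $\kw{member}\,a$, and encode $(a,i)$ by $v_a$ followed by $\kw{insert}\,i$. As in Theorem~\ref{thm:general}, the facts form a certificate scheme, now with $g,w=O(k)$. Its cost is $\Omega(k/\log k)$ by Corollary~\ref{cor:cert}, and \eqref{eq:time} holds with $n=m/2$.

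For the upper bound, make the items leaves of a tree of arity $d=\lceil\sqrt k\,\rceil$ and height $O(k/\log k)$. For a node $\nu$, we use three kinds of facts without names:
\begin{itemize}
\item[(i)] exactly $c$ of the first $j$ instructions insert below $\nu$;
\item[(ii)] the insertions below $\nu$ numbered $d\lfloor c/d\rfloor+1,\dots,c$ go to a given sequence of children;
\item[(iii)] exactly $c'$ of the first $d\lfloor c/d\rfloor$ insertions below $\nu$ go to a given child.
\end{itemize}
They have logarithmic length, since $d\log d=O(k)$. We maintain (i) at the root, and (ii) and (iii) at every inner node for its current count $c$. Instances which speak of no instruction are valid and need no derivation. Fact (i) at a child follows in one step from (i), (ii) and (iii) at its parent. Descending in this way to the leaf $i$ answers $\kw{member}\,i$. For $\kw{insert}\,i$ we make the same descent. At each node, (i), (ii) and the current instruction give the next instance of (ii). When the count reaches a multiple of $d$ they give instead, together with the old instances of (iii), the $d$ new ones, in $d$ steps. This is $O(1)$ amortised steps per level.
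\end{proof}

The lower bound passes to every problem over an alphabet of size $m^{O(1)}$ which contains $\SetP_m$ as a special case. Updatable arrays are one example. Union--find on $m+1$ elements is another: insertion is union with a distinguished element, and membership is a test of equivalence with it. With assignment, these problems take constant and inverse-Ackermann amortised time~\cite{Tar}, respectively. Without it they need $\Omega(\log m/\log\log m)$, even in the richer languages of Section~\ref{sec:key}. The upper bound shows that no more can be deduced from Definition~\ref{def:ded} for $\SetP_m$. We do not claim that a lazy program attains it.

\section{Related Work}\label{sec:rw}

The closest work is Pippenger's~\cite{Pip}. His problem applies one fixed permutation to successive batches of atoms, and his proof counts the ways in which a strict pure program can rearrange a batch. He also gives the general simulation of mutation with logarithmic overhead, so that the gap in Theorem~\ref{thm:atoms} is the largest possible for pointer machines. The lazy solution of Bird, Jones and de Moor~\cite{BJM} shares the work of permuting among all batches, including those yet to come. Okasaki~\cite{Oka} gives many other uses of laziness in place of assignment. Ben-Amram and Galil~\cite{BG} prove a logarithmic gap between pointers and addresses for incompressible data. Their question differs from ours, since \Store\ is solved in real time by a pointer machine.

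Our combinatorial tools come from the theory of data structures. Geometric epochs are the chronogram method of Fredman and Saks~\cite{FS}. Keeping a few cells which resolve many queries is cell sampling~\cite{PTW}, and Larsen~\cite{Lar} combined the two to obtain bounds of order $(\log n/\log\log n)^2$. Certificates for static structures are studied by Wang and Yin~\cite{WY}. The count of close pairs in Theorem~\ref{thm:atoms} follows Chazelle's argument for range reporting~\cite{Cha}. What we add is the reading of lazy evaluation as deduction, and a problem for which these methods become effective on that reading although it is trivial with mutable memory. The graph of all facts ever written, whose out-degree stays bounded, is what makes clusters and close pairs countable.

Memory checking is a close relative. A checker has to detect stale answers from an untrusted memory, and this costs $\Omega(\log n/\log\log n)$ probes per access~\cite{DNRV,BKV}. The lower bound of Theorem~\ref{thm:set} expresses the same phenomenon, and its upper bound uses a standard counting tree in the style of Dietz~\cite{Die}. A bound of that size per access would not separate anything over a finite alphabet, where reading an address already takes logarithmic time.

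Finally, much is known about the invariance of cost models for the $\lambda$-calculus: for time up to a polynomial~\cite{ADL,FKR}, and for space up to a constant factor, down to logarithmic space~\cite{ADLV,Bal}. Our results show that, for on-line computation, the steps of the usual call-by-value, call-by-name and call-by-need machines cannot match imperative time up to a constant factor.

\section{Conclusions}

Assignment gives an asymptotic advantage which higher-order functions, laziness and data encoding together cannot recover. For on-line computation on pointer machines, the worst-case factor is $\Theta(\log n)$ in the presence of atoms. Over finite alphabets it lies between $\log n/\log\log n$ and $\log n$. A sound cost analysis based on pure abstract machines will thus never certify a linear bound for \Store, however precise it is and whichever program it is given.

Two questions are not settled here. We do not know whether the factor $\log\log n$ can be removed from Theorem~\ref{thm:local}. And all our bounds, like Pippenger's, require each answer to be given before the next request is seen. They say nothing about programs which receive their whole input in advance.

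\end{document}
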